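\documentclass[12pt]{amsproc}
\usepackage{amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Classification of C*-algebras of labelled spaces]{Classification of C*-algebras of labelled spaces and of amenable actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The C*-algebra of a labelled space is a crossed product of its diagonal by an amenable partial action of a free group. We classify the separable C*-algebras of labelled spaces, together with all separable nuclear crossed products of totally disconnected spaces by free groups. The invariant is a monoidal groupoid of projections, which we compute from the dynamics. No assumption is made on ideals, periodic points or real rank. As a consequence, homotopy equivalent algebras in this class are stably isomorphic.
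\end{abstract}

\maketitle

\section{Introduction}

Many C*-algebras are built from combinatorial data, and a basic problem is to decide when two sets of data give the same algebra. Labelled spaces were introduced by Bates and Pask \cite{BP,BCP} as a common source for the algebras of graphs, ultragraphs and subshifts. Boava, de Castro and Mortari identified the spectrum of the diagonal C*-subalgebra of a labelled space with a tight spectrum \cite{BCM1}, and then described the whole algebra by a partially defined local homeomorphism of that space \cite{BCM2}. This places these algebras among the crossed products of totally disconnected spaces by amenable partial actions of free groups.

Several parts of this larger class have been classified. Giordano, Putnam and Skau treated minimal homeomorphisms \cite{GPS}, and Herstedt extended their theorem to certain non-minimal ones \cite{Her}. Minimal, topologically free, amenable actions of non-abelian free groups on compact spaces give Kirchberg algebras \cite{GGKN}. Algebras that absorb $\mathcal O_\infty$ are classified by ideal-related $KK$-theory \cite{Gabe}. Eilers, Restorff, Ruiz and S{\o}rensen classified all unital graph algebras \cite{ERRS}. Their theorem is the closest to ours, since it allows finite and infinite subquotients as well as circles of representations, but a unital graph algebra has only finitely many gauge-invariant ideals. Our goal is to classify the whole class.

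\begin{theorem}\label{main}
Let each of $A$ and $B$ be the C*-algebra of a countable normal labelled space, or a nuclear reduced crossed product of a second countable, locally compact, totally disconnected Hausdorff space by a countable free group. More generally, let them be C*-algebras of amenable ample graphs. The following are equivalent.
\begin{enumerate}[(i)]
\item $A\otimes\KK\cong B\otimes\KK$.
\item $A\otimes\KK$ and $B\otimes\KK$ are homotopy equivalent.
\item The symmetric monoidal groupoids $\Pi(A)$ and $\Pi(B)$ are equivalent.
\end{enumerate}
If $A$ and $B$ are unital, then $A\cong B$ if and only if some equivalence in (iii) preserves the isomorphism class of the unit projection.
\end{theorem}

The objects of $\Pi(A)$ are the projections over $A$, and its morphisms are partial isometries taken modulo $K_1$ of the ideal they generate. It is computed by a single boundary map on integer valued functions (Proposition \ref{compute}). It determines the ordered K-theory of the ideals generated by projections. We do not decide whether ideal-related K-theory alone is a complete invariant.

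The proof is an approximate intertwining. Its starting point is the technique of spreading a unitary along a Rokhlin tower, as in \cite{Berg,Ror93}, and our approximate representations are related to the approximate conjugacies of Lin and Matui \cite{LM}. The main difficulty is that periodic points carry no towers, and representations with the same K-theory can then be far from unitarily equivalent. We overcome it by constructing representations that have at most one short cycle in each orbit, and proving uniqueness for these.

Section 2 contains the preliminaries, and Section 3 the combinatorial tools. In Section 4 we define and compute the invariant. Approximate representations are constructed in Section 5 and shown to be unique in Section 6. Theorem \ref{main} is proved in Section 7, and Section 8 gives an example.

\section{Preliminaries}

Throughout, spaces are second countable, locally compact, Hausdorff and totally disconnected.

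\subsection{Ample graphs}

An \emph{ample graph} $\Gamma$ consists of spaces $X$ of vertices and $E$ of edges, and local homeomorphisms $s,r:E\to X$. Paths may traverse edges in either direction. The reduced paths form an ample Hausdorff groupoid $G$, whose orbits are the components of $\Gamma$. A \emph{cycle} is an embedded circle, and its \emph{holonomy} is the arrow that goes once around it. We call $\Gamma$ \emph{amenable} if $G$ is amenable, or equivalently if $C^*_r(G)$ is nuclear \cite{ADR}. In that case each component has at most one cycle. \emph{All ample graphs below are amenable.}

By a \emph{bisection} we mean a compact open bisection, regarded also as a partial homeomorphism and as a partial isometry. The arrow of $u$ with source $x$ is $u_x$. The bisections from $U$ to $U$ form a group $[[U]]$, whose elements we extend by the identity outside $U$. A \emph{transposition} is an element $u+u^*$, where $u$ has disjoint source and range.

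Partition $E$ into bisections $t_1,t_2,\dots$. They define a semi-saturated partial action of a free group with transformation groupoid $G$. Hence \cite{Exel} $C^*(G)$ is universal for a representation of $C_0(X)$ and partial isometries satisfying
\begin{equation}\label{rel}
t_a^*t_a=1_{s(t_a)},\qquad t_a1_Vt_a^*=1_{t_aV}\quad(V\subseteq s(t_a)\text{ compact open}).
\end{equation}
Actions of free groups are included through their Schreier graphs. Attaching a ray to each vertex gives the \emph{stabilization} of $\Gamma$, with vertex space $X\times\N$ and algebra $C^*(G)\otimes\KK$.

\subsection{Labelled spaces}

A local homeomorphism $\sigma:D\to X$, with $D\subseteq X$ open, has an ample graph with one edge from $x$ to $\sigma x$ for each $x\in D$. We name this edge $x$. Its groupoid is the Deaconu--Renault groupoid of $\sigma$, which is amenable.

A labelled space is \emph{normal} if it is weakly left-resolving and its accommodating family is closed under relative complements. We call it \emph{countable} if this family and the alphabet are countable. By \cite{BCM2}, its C*-algebra is that of a map $\sigma$ on the tight spectrum. Conversely, given $\sigma$, partition $D$ into compact open sets on which $\sigma$ is injective, label each edge by the set containing it, and let the compact open subsets of $X$ be the accommodating family. The relations of this labelled space are equivalent to \eqref{rel}.

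\subsection{Flux and K-theory}

The \emph{flux} of a path is the signed sum of its edges. Summing over the arrows of a bisection $u$ gives $\fl(u)\in C_c(E,\Z)$. Flux is additive for composition and for disjoint unions. If
\[\partial=r_*-s_*:C_c(E,\Z)\to C_c(X,\Z),\]
where $r_*$ and $s_*$ sum over fibres, then $\partial\fl(u)=1_{r(u)}-1_{s(u)}$. An arrow is determined by its source and its flux.

Attaching trees turns $\Gamma$ into the Schreier graph of a global action, with $C^*(G)$ as a full corner. The theorem of Pimsner and Voiculescu \cite{PV} therefore gives
\begin{equation}\label{PV}
K_0(C^*(G))=\operatorname{coker}\partial,\qquad K_1(C^*(G))=\ker\partial.
\end{equation}
The first identification is induced by $C_0(X)\subseteq C^*(G)$. The second is given, up to sign, by the index of the compression to the half-tree beyond each edge, so it sends $w\in[[U]]$ to $\fl(w)$. The same applies to the ideal $C^*(G|_W)$ of an open invariant set $W$.

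\begin{lemma}\label{ideal}
An ideal of $C^*(G)$ generated by a projection over $C^*(G)$ is of the form $C^*(G|_W)$.
\end{lemma}

\begin{proof}
The ideal $I$ is invariant under the circle action given by any locally constant $c:E\to\Z$, since homotopic projections generate the same ideal. Passing to a closed invariant set, we may assume $I\cap C_0(X)=0$. Suppose $b\in I$ is positive and non-zero, and choose $x\in X$ with $b(x)>0$. Choose $c$ with non-zero sum along the cycle in the orbit of $x$, if there is one. The average $b_0\in I$ of $b$ is a limit of functions supported on a subgroupoid with trivial isotropy at $x$. So $\|1_Vb_01_V-b(x)1_V\|\to0$ as $V$ shrinks to $x$. Then $1_V\in I$ for small $V$, a contradiction.
\end{proof}

\subsection{Markers}

A set $C$ is \emph{$k$-separated} for $\sigma$ if $\sigma^jC\cap C=\emptyset$ for $1\le j\le k$. A \emph{run} of a partial injection is a maximal non-periodic orbit segment, and its first and last points, if they exist, are \emph{ends}. We need two forms of Krieger's marker lemma \cite{Kri}.

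\begin{lemma}\label{marker}
\begin{enumerate}[(i)]
\item If $D_0\subseteq D$ is compact open and has no point of period at most $k$, then there is a $k$-separated compact open $C\subseteq D_0$ which every point of $D_0$ reaches under $\sigma$ in bounded time.
\item If all runs and cycles of a homeomorphism between clopen subsets of a compact space have more than $k$ points, then the space can be cut, in a locally constant way, into orbit segments having between $k/2$ and $3k$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cover $D_0$ by finitely many $k$-separated compact open sets, and combine them two at a time. Given $C_1$ and $C_2$, delete from $C_2$ the points that reach $C_1$ in $1,\dots,k$ steps. Then delete from $C_1$ the points that reach the remainder of $C_2$ in $1,\dots,k$ steps. The union is $k$-separated and is reached from $C_1\cup C_2$ within $2k$ steps. For (ii), a greedy choice over such a cover gives a clopen maximal $k$-separated set. Assign each point to the nearest marker, breaking ties towards the earlier one.
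\end{proof}

\section{Surgery on ample graphs}

We first show that a compact part of $\Gamma$ is the graph of a map, apart from a sparse set of edges. Partial orientations obtained from amenability are used in a similar way by Naryshkin and Vaccaro \cite{NV}.

\begin{lemma}\label{orient}
Let $K\subseteq E$ be compact open and $m\ge1$. There are a compact open $\Sigma\subseteq K$, whose edges we call \emph{breaks}, and an orientation making $K\setminus\Sigma$ the graph of a local homeomorphism $\sigma$ with compact open domain $D$, such that, with distances measured in $K$:
\begin{enumerate}[(i)]
\item each break is at distance more than $m$ from all other breaks and from all cycles of length at most $m$;
\item a reduced path of length $m$ in $K\setminus\Sigma$ starts at each endpoint of each break.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=4m$ and $\delta=1/(100M)$. Amenability gives, for the vertices $x$ of $K$, finitely supported probability measures $\mu_x$ on the trees of reduced paths from $x$. They can be taken locally constant in $x$, and within $\delta$ of each other in $\ell^1$ across edges of $K$. For an edge $e$ directed away from $x$, with reverse $\bar e$, let the \emph{weight} $p(e)$ be the $\mu_x$-mass of the half-tree beyond $e$. The weights leaving a vertex sum to at most $1$. Also $p(e)+p(\bar e)\ge1-\delta$, and $p(e)\ge p(e')-\delta$ if $e'$ follows $e$ in a reduced path.

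Orient each edge so that its weight is at least $(1-\delta)/2$. Out-degrees are then at most $2$. Call a vertex of out-degree $2$ a \emph{fork}. A reduced path ending at a fork can be continued by one of its out-edges. Hence every edge of a reduced path of length at most $3M$ between forks has weight at least $2/5$ in both directions.

Consider a simple path, possibly closed, of length at most $M$ between forks. No vertex has three outgoing directions of weight at least $2/5$. So the first and last edges point into the path, and the first vertex $z$ at which the direction changes has out-degree $0$. Reversing the part of the path before $z$ removes one fork and creates none. All edges still have weight at least $2/5$, so the operation can be repeated with the remaining forks.

Cover the compact space of simple paths of length at most $M$ by finitely many clopen families, so small that within a family the paths share at most their extreme vertices. Perform the operation simultaneously within each family in turn. Afterwards the forks are more than $M$ apart and lie on no cycle of length at most $M$. Nor are they within $M$ of such a cycle: the path from the fork to the cycle, around it and back would give a vertex with three directions of weight at least $2/5$.

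Declare one out-edge of each fork a break. If (ii) fails at an endpoint $x$ of a break, then the side of $x$ is a finite tree. Direct this tree towards $x$ and the break away from $x$. That break is then no longer needed.
\end{proof}

We view $f\in C_c(X,\N)$ as $f(x)$ \emph{tokens} at each $x$, that is, as the set $\{(x,i):i<f(x)\}$. Bisections between such functions are taken in $G\times(\N\times\N)$. Let $\gen f$ be the union of the orbits meeting $\supp f$, and call $f\ge0$ \emph{full} if $\gen f=X$.

\begin{lemma}\label{realize}
\begin{enumerate}[(i)]
\item If $f,g$ are full and $g-f=\partial h$, then there is a bisection from $f$ to $g$ with flux $h$.
\item If $f\in C_c(X,\Z)$ and $nf+\partial h\ge c$ with $n\ge1$ and $c$ full, then $f+\partial h'$ is full for some $h'\in C_c(E,\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact open $K\supseteq\supp h$ with the following property: each component of $(X,K)$ that contains an edge, or meets the support of a given function, meets the support of each given full function. The distances involved are bounded by compactness. Apply Lemma \ref{orient} with $m$ large. The balls of radius $m/3$ about the breaks are disjoint trees, and both halves of each ball contain as many tokens as we wish.

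In (i), match $|h(e)|$ tokens of $f$ with tokens of $g$ across each break $e$, and remove them, so that $h$ vanishes on $\Sigma$. In (ii), move fewer than $n$ tokens of $c$ across each break to make $h|_\Sigma$ divisible by $n$, and absorb $\partial(h|_\Sigma)/n$ into $f$. Thus we may assume that $h\in C_c(D,\Z)$, that $\partial h=\sigma_*h-h$, and that the components of $\sigma$ have the property above.

(i) Choose $t$ such that each point of the three supports is joined to $\supp f$ and to $\supp g$ by $\sigma$-paths of length less than $t$. Let $f^\sharp$ count the passages through each edge when all tokens of $f$ move $t$ steps forward, stopping if they leave $D$. Define $g^\sharp$ likewise and put $u=\max(f^\sharp,g^\sharp+h)$. Then $f+\sigma_*u\ge u$, because both entries of the maximum satisfy this inequality. Set
\[u_0=0,\qquad u_{j+1}=\min(u,f+\sigma_*u_j),\qquad u_\infty=\sup u_j\ge f^\sharp.\]
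Since $0\le u_{j+1}-u_j\le f+\partial u_j$, moving tokens forward gives a bisection from $f$ to $f+\partial u_j$ with flux $u_j$.

We claim $u_\infty=u$. Call $y$ \emph{active} if $(f+\sigma_*u_\infty)(y)>0$. If $y$ is active and $u(y)>0$, then $\sigma y$ is active. At a point where $u_\infty<u$ we have $u_\infty=f+\sigma_*u_\infty$, and $u_\infty<u$ at some preimage. So if the claim fails, there is a backward orbit $x_0,x_1,\dots$ of such points. Along it $u_\infty$ is non-increasing, hence constant for $i\ge i_0$. For these $i$ neither $f$ nor any other preimage contributes, so $u_{j+1}(x_i)\le u_j(x_{i+1})$. Induction on $j$ shows that these $x_i$ are inactive.

Take $i\ge i_0+t$. Then $f^\sharp(x_i)=0$, so $(g^\sharp+h)(x_i)>0$. Hence $x_i=\sigma^jz$ for some $z\in\supp g\cup\supp h$, with $u>0$ at $\sigma z,\dots,\sigma^jz$. There are $a,b<t$ with $\sigma^az\in\sigma^b(\supp f)$, so $\sigma^az$ and $\sigma^{a+1}z$ are active. If $a\ge j$, then $x_{i-a+j}$ is active. If $a<j$, then $x_i$ is active. Both are impossible, and the claim follows.

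By compactness $u_j=u$ for large $j$. Symmetrically, there is a bisection with flux $u-h$ from $g$ to $g+\partial(u-h)=f+\partial u$. This proves (i).

(ii) Put $h'=\lceil h/n\rceil$ and $g=f+\partial h'$. Since $f+\sigma_*h'\ge h/n$, we have $g\ge0$. Let $d=nh'-h\ge0$, and let $Z$ be the closed union of the $\sigma$-components missing $\supp g$. On $Z$ we have $d\ge c+\sigma_*d$. Suppose $Z$ meets $\supp c$. The set $Z_1$ where $d|_Z$ is maximal is then compact and forward invariant, so $Z_2=\bigcap_j\sigma^jZ_1$ is non-empty and $\sigma Z_2=Z_2$. Some point of $\supp c$ flows into $Z_2$, with $d\ge1$ along the way. At its first point in $Z_2$, the value of $c+\sigma_*d$ exceeds the maximum of $d$. This contradiction shows that $g$ is full.
\end{proof}

For minimal homeomorphisms the next result is due to Matui \cite{Mat}.

\begin{proposition}\label{length}
Every $w\in[[U]]$ with $\fl(w)=0$ is a product of two elements of finite order. In particular, it is joined to $1_U$ by a piecewise smooth path of unitaries in $1_UC^*(G)1_U$ of length at most $2\pi$.
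\end{proposition}

\begin{proof}
Let the paths of $w$ lie in $K$ and have length at most $\ell$. Apply Lemma \ref{orient} with $m=20\ell$. We construct a compact open set of edges, the \emph{cuts}, which contains $\Sigma$ and meets every infinite forward orbit of $\sigma$. We also construct $f\in[[U]]$ of finite order such that the paths of $wf^{-1}$ avoid the cuts. By compactness the uncut edges form finite trees of bounded size, so $wf^{-1}$ has finite order too. The element $f$ has three kinds of parts, with disjoint supports.

\emph{Breaks.} Equally many paths of $w$ cross a break in each direction. Pair their sources, and let $f$ exchange each pair across the break.

\emph{Short cycles.} Let $P$ be the compact set of points of period at most $\ell$. Take a cycle $S\subseteq P$ and an edge $c\in S$. The coefficients $n_x$ of $c$ in $\fl(w_x)$ sum to zero. Permute the points with $n_x\ne0$ cyclically, using at $x$ the arrow in which $c$ has coefficient $n_x$. This has finite order, and extends to an element $f_S$ of finite order supported on small neighbourhoods of these points. The paths of $wf_S^{-1}$ avoid $c$, hence a compact open neighbourhood $O_S$ of $c$.

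Partition $P$ into finitely many invariant relatively clopen sets $P_j$ such that each cycle in $P_j$ meets $O_{S_j}$. Let $C_j\subseteq O_{S_j}$ be a small compact open neighbourhood of $P_j\cap O_{S_j}$, and cut its edges. Let $f$ equal $f_{S_j}$ on those orbits of $f_{S_j}$ which contain a point whose path uses $C_j$. Then $wf^{-1}$ avoids $C_j$.

On these orbits, the paths of $f$ and $w$ stay at distance at least $10\ell$ from the breaks. They also stay within a $\sigma$-distance $R\ge\ell$ of $C_j$, where $R$ does not change as $C_j$ shrinks. Let $Z_j$ be the set of all edges satisfying these two bounds. For small $C_j$ the sets $Z_j$ are disjoint, because the $P_j$ lie in different orbits. We may also assume that the first $3R$ iterates of the $C_j$ lie in a neighbourhood $N$ of $P$ on which $\sigma$ is injective. An infinite forward orbit $(y_i)$ in $Z=\bigcup Z_j$ then lies in $N$ for $i\ge R$. Since $y_{2R+a}=\sigma^bc$ for some $a,b\le R$ and $c\in\bigcup C_j$, injectivity gives $y_{2R+a-b}=c$. So this orbit meets a cut.

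\emph{Markers.} Apply Lemma \ref{marker}(i), with $k=\ell$, to the edges outside $Z$ at distance more than $2\ell$ from the breaks. Cut the resulting set $C$. Now every infinite forward orbit meets a cut. For $c\in C$, let $z(c)$ be the first later point of its forward orbit which is a cut or lies outside $D$. The fibres of $z$ have bounded size.

A path $w_x$ that uses $C$ uses no cut outside $C$. It crosses at most one edge $o(x)\in C$ forwards and then at most one edge $d(x)\in C$ backwards; we write $*$ for a missing edge. If both exist, they lie in the same fibre of $z$. Among the finitely many $x$ belonging to one fibre, each value occurs equally often as $o(x)$ and as $d(x)$, because $\fl(w)=0$. Choose, in a locally constant way, a permutation $f$ of these points with $o(fx)=d(x)$. Then $fx$ and $wx$ are joined by a path without cuts, and we define $f_x$ as $w_x$ followed by this path. Around a cycle of $f$ every cut has total coefficient zero, so the product of the arrows is trivial. Hence $f$ has finite order.
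\end{proof}

\section{The groupoid of projections}

\begin{definition}
For a C*-algebra $A$, the objects of $\Pi(A)$ are the projections in matrix algebras over $A$. There are morphisms $p\to q$ only if $p$ and $q$ generate the same ideal $I$. They are represented by partial isometries $v$ from $p\oplus e$ to $q\oplus e$, where $e$ is a projection over $I$. We identify $v$ with $v\oplus e'$, allow the added summands to be reordered, and identify $v$ with $v'$ if $[v^*v']=0$ in $K_1(I)$. The monoidal operation is the direct sum.
\end{definition}

Thus two generators of $I$ are isomorphic exactly when they have the same class in $K_0(I)$, and the morphisms between them form a $K_1(I)$-torsor. Clearly $\Pi(A)\simeq\Pi(A\otimes\KK)$. Homomorphisms induce symmetric monoidal functors. Homotopic homomorphisms induce isomorphic functors, since a path of projections determines a partial isometry up to homotopy.

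\begin{definition}
The objects of $\Pi(\Gamma)$ are the functions in $C_c(X,\N)$. If $\gen f=\gen g$, then $\Hom_\Gamma(f,g)$ is the set of $h\in C_c(E,\Z)$ supported over $\gen f$ with $\partial h=g-f$. Otherwise it is empty. Composition and the monoidal operation are both addition.
\end{definition}

By Lemma \ref{realize}(i), $\Pi(\Gamma)$ is a quotient of the category of bisections studied by Li \cite{Li}. The positivity argument below follows Boyle and Handelman \cite{BH}.

\begin{proposition}\label{compute}
There is a symmetric monoidal equivalence $\Pi(\Gamma)\simeq\Pi(C^*(G))$.
\end{proposition}

\begin{proof}
Send $f$ to the projection onto its tokens, and $h$ to a bisection with flux $h$. By \eqref{PV} and Lemma \ref{realize}(i), this is a well defined, fully faithful, symmetric monoidal functor. Let $p$ be any projection. By Lemma \ref{ideal} we may assume that it generates $C^*(G)$. Choose $f\in C_c(X,\Z)$ representing $[p]$. We must find a full representative.

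Suppose that no $h\in C_c(E,\mathbb Q)$ satisfies $f+\partial h\ge0$. For each $n$, partition $t_1,\dots,t_n$ into cells, with mesh tending to zero. Choose increasing finite Boolean rings $\mathcal B_n$, exhausting the compact open subsets of $X$ and containing the sources and ranges of the cells. Farkas' lemma gives, for large $n$, an $\N$-valued measure $\mu_n$ on $\mathcal B_n$ with $\mu_n(f)<0$ and $\mu_n(sO)=\mu_n(rO)$ for every cell $O$. Represent each atom $V$ by a set of $\mu_n(V)$ points, and each cell by a bijection. Each relation \eqref{rel} holds for large $n$, so we obtain a homomorphism $C^*(G)\to\prod M_{k_n}/\bigoplus M_{k_n}$. The image of $p$ lifts to projections whose ranks are eventually $\mu_n(f)$, which is absurd.

So the class of every projection has a positive multiple represented by a non-negative function. Choose a compact open $V$ with $1_V$ full. For some $n$, the class $n[p]-[1_V]$ is that of a projection, and Lemma \ref{realize}(ii) finishes the proof.
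\end{proof}

\section{Approximate representations}

Let $\Gamma$ and $\Lambda$ be ample graphs with groupoids $G$ and $H$. If they have the same vertex space, a \emph{matching} is a family of bijections
\[\Theta:\Hom_\Gamma(1_U,1_V)\to\Hom_\Lambda(1_U,1_V)\]
compatible with composition and disjoint unions. Given a matching, $G$ and $H$ have the same open invariant sets, hence the same orbit closures. In particular:
\begin{equation}\label{finite}
\text{if $V$ is open and one of $Gx\cap V$, $Hx\cap V$ is finite, then they are equal.}
\end{equation}

\begin{lemma}\label{match}
An equivalence $\Theta:\Pi(\Gamma)\to\Pi(\Lambda)$ gives a matching of the stabilizations, after a suitable identification of their vertex spaces. If the vertex spaces are compact and $\Theta$ preserves the class of $1$, no stabilization is needed.
\end{lemma}

\begin{proof}
We build an isomorphism $U\mapsto U'$ of the Boolean rings of compact open sets, with morphisms $\eta_U:\Theta(1_U)\to1_{U'}$ that add over disjoint unions. We go back and forth over finite subrings. If an atom splits as $U_1\sqcup U_2$, realize $\eta_U$ by a bisection from $\Theta(1_{U_1})+\Theta(1_{U_2})$, using Lemma \ref{realize}(i). This splits both $U'$ and $\eta_U$. Splittings of $U'$ are pulled back through an inverse equivalence in the same way. In the compact case start from the whole space. In the stable case new atoms can be added on either side, since every object is isomorphic to a set outside any given compact set. Conjugation by the $\eta_U$ gives the matching.
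\end{proof}

Fix a matching. A \emph{model} of $\Gamma$ in $H$ consists of $H$-bisections $t_{a,n}$, defined for each $a$ and all large $n$ and with the same source as $t_a$, such that for each compact open $V\subseteq s(t_a)$ we eventually have
\[t_{a,n}V=t_aV,\qquad\fl(t_{a,n}|_V)=\Theta\fl(t_a|_V).\]
A $G$-bisection $u$ is a finite union of restrictions of words in the $t_a$. Substitution gives $H$-bisections $u_n$, which converge uniformly to $u$ as maps. For large $n$ they do not depend on the chosen expression, have the source and range of $u$ and flux $\Theta\fl(u)$, and satisfy $(uv)_n=u_nv_n$.

Consider a graph whose edges are given by bisections of a groupoid. A set of its cycles is \emph{tame} if no two lie in the same orbit of that groupoid, and each holonomy is non-trivial and generates the isotropy group. A model is \emph{tame} if, for each $k$ and all large $n$, the cycles of length at most $k$ in the graph of $t_{1,n},\dots,t_{k,n}$ form a tame set. The constant model of $\Gamma$ in $G$ is tame.

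\begin{lemma}\label{persist}
Let $\Delta$ be the graph of finitely many $H$-bisections, and fix $k$.
\begin{enumerate}[(i)]
\item If its cycles of length at most $k$ are tame, the same holds, for large $n$, for the graphs $\Delta_n$ obtained by substituting a tame model of $\Lambda$.
\item A compact tame set of cycles of length at most $k$ has a tame neighbourhood among the cycles of length at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii) use the constant model. In either case, a failure gives cycles $S_n,S_n'$ of $\Delta_n$ violating tameness. Passing to a subsequence, they converge to closed paths winding around cycles $S,S'$ of the given tame set.

Let $\gamma$ be the word around $S$ at a vertex $z$. Since it generates the isotropy, near $z$ we have $\gamma=\beta^{-1}\eta\beta$, where $\eta$ is the word around a cycle of $\Lambda$. This identity persists after substitution. The vertices of $S_n$ near $z$ form one $\gamma_n$-orbit. So $\beta_n$ carries them onto the vertices near $\beta z$ of a cycle $\widehat S_n$, of bounded length, in the model of $\Lambda$. The two holonomies are conjugate, so that of $S_n$ is a generator. If $S_n$ and $S_n'$ lie in one orbit for infinitely many $n$, then $\widehat S_n=\widehat S_n'$ for such large $n$. Hence $S$ and $S'$ lie in one orbit and are equal. Using the same $z$ and $\beta$ for both gives $S_n=S_n'$.
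\end{proof}

\begin{proposition}\label{exist}
Every matching has a tame model.
\end{proposition}

\begin{proof}
Fix $k$ and apply Lemma \ref{orient} to $t_1\cup\dots\cup t_k$ with $m=k$. The map $\sigma$ is injective on a compact open neighbourhood $N$ of its points of period at most $k$. Partition $D$ and $\Sigma$ into small cells. Using Lemma \ref{realize}(i), replace the bisection on each cell by an $H$-bisection with the same source and range and with the flux prescribed by $\Theta$. Let $\tau$ be the resulting replacement of $\sigma$. If the cells are small enough, then $\tau$ is injective on $N$, and by compactness all cycles of length at most $k$ in the new graph are $\tau$-cycles in $N$. Call these cycles \emph{short}. All these properties survive if $\tau$ is multiplied on the right by transpositions that preserve the cells. It suffices to make the short cycles tame in this way.

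For a finite $S\subseteq D$, let $V(S)$ be the union of the cells meeting $S$. Let $R$ be the union of the $\sigma$-cycles $S$ of length at most $k$ whose orbit meets $V(S)$ only in $S$. By \eqref{finite} either groupoid may be used here. The set $R$ is compact, since the presence of a further point is an open condition. Each point of such an $S$ has a $\tau$-preimage in $V(S)$, because $\tau$ and $\sigma$ agree on cells. Hence $\tau$ permutes $S$, and $\sigma^{-1}\tau$ preserves the cells of its points. Symmetrically, a short $\tau$-cycle $S$ whose orbit meets $V(S)$ only in $S$ lies in $R$. By \eqref{finite}, distinct cycles of $R$ lie in distinct $H$-orbits.

Let $S\subseteq R$ be a cycle and $y\in S$. Extend an element of $G_y^y$ to a bisection $u$ on a small neighbourhood of $y$, and restrict $\Theta\fl(u)$ to the $H$-orbit of $y$. Compact open subsets of $V(S)\setminus S$ contribute nothing to this restriction. We thus obtain a homomorphism $G_y^y\to H_y^y$, and $\Theta^{-1}$ gives its inverse. Consequently, if $\tau$ is transitive on $S$, its holonomy is a generator.

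A product of transpositions makes $\tau$ transitive on a given $S$. By Lemma \ref{persist}(ii), it also makes $\tau$ transitive on the nearby cycles of $R$. Partition $R$ accordingly into finitely many invariant relatively clopen sets, and restrict each transposition so that its support meets $R$ only in the corresponding set. After multiplying by all of them, $R$ is a tame set of $\tau$-cycles. Enlarge it to a tame set $T$ of cycles which is clopen in the set of short periodic points. Call the remaining short cycles \emph{bad}.

Let $\ell$ be the least length of a bad cycle. The bad cycles of length $\ell$ form a compact set. Each has a point $y$ whose cell contains another point $y'$ of its orbit, off the cycle and outside $R$. Let $t$ be a transposition exchanging a small neighbourhood $O$ of $y$ with one of $y'$, with support disjoint from $R$. Taking inverses in $N$, we may assume
\[\tau^iO\cap tO=\emptyset\quad(|i|\le\ell),\qquad\tau^iO\cap O=\emptyset\quad(0<|i|<\ell).\]
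Every cycle of $\tau t$ meeting $O\cup tO$ is longer than $\ell$, as one sees by following it forwards from $tO$ or backwards from $O$. Finitely many such sets $O$ meet all the bad cycles of length $\ell$. Apply the transpositions in turn, each restricted to a small neighbourhood of the bad $\ell$-periodic points remaining in its set $O$, so that the displayed conditions persist. Remove from $T$ the cycles that meet a support, and declare all new short cycles bad. Then $T$ remains tame and clopen and contains $R$, and $\ell$ has increased. After at most $k$ rounds no bad cycle is left.
\end{proof}

\section{Uniqueness}

\begin{theorem}\label{unique}
Let $(t_{a,n})$ and $(t'_{a,n})$ be tame models for the same matching. Fix $\varepsilon>0$, finitely many indices $a$ and finitely many compact open sets. For all large $n$ there is a unitary $v$ in the unitization of $C^*(H)$, commuting with these sets, such that $\|vt'_{a,n}v^*-t_{a,n}\|<\varepsilon$ for these $a$.
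\end{theorem}

We begin with two analytic lemmas. Let $\sigma$ be injective on each set of a finite compact open partition $D=\bigsqcup D_e$. Let $\A_0$ be a finite Boolean ring of compact open sets containing all $D_e$ and $\sigma D_e$. Let $\A_{j+1}$ be generated by $\A_j$ and the sets $\sigma(D_e\cap V)$, $V\in\A_j$. Fix $m$. A family $(T_e)$ of partial isometries in $C^*(H)$ is \emph{admissible} if $T_e^*T_e=1_{D_e}$ and $T_e1_VT_e^*=1_{\sigma(D_e\cap V)}$ for $V\in\A_m$. Its transfer map is $\Phi(x)=\sum_eT_e^*xT_e$.

\begin{lemma}\label{average}
Let $(T_e)$ be admissible. Let $w_t$ be a piecewise smooth path of unitaries, starting at $1$, of length at most $2\pi$, commuting with $\A_m$ and equal to $1$ outside a compact open set $Q$. Suppose the transfer maps $\Phi_t$ of $(T_ew_t)$ satisfy $\sum_{j=1}^m\Phi_t^j(1_Q)\le\kappa$. Then there is a unitary $v$ commuting with $\A_0$ such that
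\[\|vT_ew_1v^*-T_e\|\le2\pi\kappa/m.\]
Moreover, $v$ equals $1$ on each $J\in\A_0$ with $\sigma^jJ\cap Q=\emptyset$ for $0\le j<m$.
\end{lemma}

\begin{proof}
Write $\dot w_t=iw_th_t$ and put $x_t=\sum_{j=0}^{m-1}(1-j/m)\Phi_t^j(h_t)$. The map $\Phi_t$ sends the commutant of $\A_{j+1}$ into that of $\A_j$. So $x_t$ commutes with $\A_0$, and $x_tT_ew_t=T_ew_t\Phi_t(x_t)$. Also $x_t1_J=0$. Solve $\dot v_t=iv_tx_t$ with $v_0=1$. Then
\[\frac d{dt}\big(v_tT_ew_tv_t^*\big)=iv_tT_ew_t\big(h_t+\Phi_t(x_t)-x_t\big)v_t^*=iv_tT_ew_t\Big(\frac1m\sum_{j=1}^m\Phi_t^j(h_t)\Big)v_t^*.\]
Since $\pm h_t\le\|h_t\|1_Q$, this has norm at most $\kappa\|h_t\|/m$.
\end{proof}

The next lemma requires no sparseness of $Q$ itself.

\begin{lemma}\label{absorb}
Let $(T_e)$ be an admissible family of bisections, defining a map $\tau$, and let $w_t$ and $Q$ be as in Lemma \ref{average}, without the bound $\kappa$. Suppose a bisection commuting with $\A_m$ carries $Q$ onto a disjoint set $C$. Suppose also that, for $1\le j\le m$, the set $\tau^jC$ misses $Q\cup C$ and $\tau^jQ$ misses $C$. Then the conclusions of Lemma \ref{average} hold with the bound $40m^{-1/3}$.
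\end{lemma}

\begin{proof}
Let $R$ be the rotation through $\theta=m^{-1/3}$ between $Q$ and $C$. Put $u=Rw_t$ and $c=u^*1_Cu$, and let $\Psi=u^*\Phi(\cdot)u$ be the transfer map of $(T_eu)$. A $2\times2$ computation gives
\[\sin^2\theta\cdot1_Q\le2\cdot1_C+2c.\]
For $1\le j\le m$ we have $\Psi^j(1_C)=1_{\tau^{-j}C}$, and these projections are orthogonal. Put $Y_j=\bigcup_{i\le j}\tau^{-i}(Q\cup C)$. For $j<m$ the set $C$ misses $\tau^{-1}Y_j$, so induction gives
\[\sum_{i=0}^{j+1}\Psi^i(c)\le u^*(1_C+1_{\tau^{-1}Y_j})u\le1_{Y_{j+1}}.\]
Thus Lemma \ref{average} applies to $(T_eR)$ with $\kappa=4/\sin^2\theta$. Removing $R$ costs at most $2\theta$, and $2\theta+8\pi/(m\sin^2\theta)\le40\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Call two families \emph{close} if they are within $O(m^{-1/3})$ after conjugation by a unitary commuting with the given sets, with an absolute implied constant. We fix $m$ and show that the two models are close for large $n$. We use integers $b\ll k_1\ll k$, chosen in this order and depending only on $m$, with $b$ a multiple of $m!$.

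Apply Lemma \ref{orient}, with parameter $10m$, to the union of the given $t_a$. Choose the sets $D_e$ so that each $t_a$ consists of at most three pieces: some $\sigma|_{D_e}$, the inverse of some $\sigma|_{D_{e'}}$, and breaks. Let $J$ be the set of endpoints of breaks, and let $\A_0$ contain $J$ and the given sets. Write $\tau,\tau'$ for the versions of $\sigma$ in the $n$th terms of the two models.

Let $P$ be the set of points of $\sigma$-period at most $m$. Let $N\subseteq D$ be a compact open neighbourhood of $P$, at distance more than $5m$ from $J$, on which $\sigma$ is injective. Put $U=\bigcup_{j=0}^k\sigma^jO$, where $O$ is a small compact open neighbourhood of $P$, and put $U^+=U\cap\sigma^{-1}U$ and $U^-=\sigma U^+$. The runs of $\sigma$ in $U$ have more than $k$ points, and we may assume $\sigma^jU\subseteq N$ for $j\le m$. Partition $P$ by itineraries and extend the partition to $U$. For small $O$ this gives \emph{phases} $U_i$ and a permutation $\pi$, with cycles of length at most $m$, such that
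\[\sigma(U^+\cap U_i)=U^-\cap U_{\pi(i)}.\]
We arrange that each phase is contained in or disjoint from each $V\in\A_m$ and each $\sigma((D_e\cap V)\setminus N)$. All these choices precede that of $n$.

For a bisection $\rho:U^+\to U^-$ moving the phases according to $\pi$, let $\tau[\rho]$ equal $\rho$ on $U^+$ and $\tau$ elsewhere, with the breaks of the first model. For large $n$ it is admissible and injective on $N$, and its orbits stay in $N$ for $m$ steps after visiting $U$. Put $\rho=\tau|_{U^+}$ and $\rho'=\tau'|_{U^+}$.

\medskip
\emph{Step 1: the second model is close to $\tau[\rho']$.} Choose $m$-separated markers, by Lemma \ref{marker}(i), for the points of $D\setminus U$ at distance more than $2m$ from $J$. Let $Q$ consist of the markers, the entries $\sigma^{-1}U\setminus U$ and the exits $U\setminus U^+$. A forward orbit meets $Q$ at most five times in $m$ steps. Indeed, if it re-enters $U$ within $m$ steps, it does so at the start of a run, and then stays for $k$ steps.

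Every forward orbit meets $U\cup Q$ or leaves $D$ in bounded time. Define $g=1$ on $U\cup Q$ and outside $D$, and recursively $g=(\tau|_{D_e})^{-1}g\tau'$ on the rest of $D_e$. On finitely many sets independent of $n$, it has the form $u_n^{-1}u_n'$ for a fixed $G$-bisection $u$. So for large $n$ it preserves any prescribed compact open set, with zero flux on it. We have $g\tau'g^{-1}=\tau[\rho']w$ with $w\in[[Q]]$. The conjugated breaks differ from those of the first model by a right factor $w^\flat\in[[s(\Sigma)]]$. Both $w$ and $w^\flat$ share the property just stated for $g$. Proposition \ref{length}, applied on the atoms of any prescribed finite partition, gives paths from $1$ to them.

To remove $w^\flat$, apply Lemma \ref{average} to the map which follows each break, and which directs towards its source the edges within distance $m$ on that side. Here $\kappa=1$, and the resulting unitary is $1$ at the endpoints of all other edges. To remove $w$, apply the lemma to $\sigma$, with a path commuting also with $\sigma^{-j}Q$ for $j\le m$. Here $\kappa=5$, and the unitary is $1$ on $J$.

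\medskip
\emph{Step 2: two moves.} Call an element of $[[U]]$ \emph{neutral} if it preserves each phase and has zero flux on it. Each of the following moves replaces $\tau[\rho]$ by a close family.

\begin{enumerate}[(a)]
\item Replace $\rho$ by $g\rho g^{-1}$, where $g$ is neutral and trivial at the ends of runs.
\item Replace $\rho$ by $\rho w$, where $w$ is neutral and supported on $Q\subseteq U^+$, provided that a phase-preserving bisection carries $Q$ onto a disjoint set $C$, and the points $\rho^jx$, for $x\in C$ and $0<|j|\le m$, are defined and lie outside $Q\cup C$.
\end{enumerate}

For (a), we have $g\tau[\rho]g^{-1}=\tau[g\rho g^{-1}]w$, where $w$ is the pullback of $g$ to $\sigma^{-1}U\setminus N$. This set is $m$-separated for $\tau[g\rho g^{-1}]$. By the choice of phases, $w$ preserves the atoms of $\A_m$ with zero flux on each. So Proposition \ref{length} and Lemma \ref{average} apply with $\kappa=1$. Move (b) is justified by Proposition \ref{length} and Lemma \ref{absorb}.

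It remains to connect $\rho$ and $\rho'$ by a bounded number of moves. They have the same flux on each phase, and the moves preserve this. The cycles of $\pi$ can be treated in parallel, so we assume that $\pi$ is one cycle, of length $p$.

\medskip
\emph{Step 3: small orbits.} Let $R$ be the compact set of points of $U$ whose $H$-orbit meets $U$ in at most $k_1$ points and contains no end. Let $S$ be the intersection of such an orbit with $U$. By tameness $\rho$ and $\rho'$ are transitive on $S$. Their holonomies at $y\in S$ have the same flux, so they are equal. Therefore the arrows $\rho^j\rho'^{-j}$ at $\rho'^jy$ define a phase-preserving $\gamma$ on $S$ with $\gamma\rho'=\rho\gamma$. This equation shows that $\gamma$ has the same flux on all phases. The flux of $\rho^p$ on each phase of $S$ is that of the holonomy, which is a generator. Multiplying $\gamma$ by a power of $\rho^p$, we make its flux zero on every phase.

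An element of $\Z\wr S_l$ with zero total is a product of transpositions. So $\gamma$ extends to a product of phase-preserving transpositions supported near $S$. This product conjugates $\rho'$ to $\rho$ on the nearby cycles of $R$ as well. Patch over an invariant clopen partition of $R$, as in Proposition \ref{exist}. After one move (a), we have $\rho=\rho'$ on $R$.

\medskip
\emph{Step 4: the other short cycles.} Let $R^+\supseteq R$ be the union of the cycles of length at most $k_1$ on which $\rho=\rho'$. The other $\rho$-cycles of length at most $k_1$ form a compact set $Q_0$. The $H$-orbit of each of them contains a further point of $U$. By tameness that point lies on a run or cycle with more than $k$ points. There we can place three phase-preserving copies of the short cycle, with all their points more than $2k_1+2$ steps from each other and from the ends.

This choice extends to nearby cycles. Distinct cycles lie in distinct $H$-orbits, so local choices can be patched without collisions. We obtain a compact open $Q\supseteq Q_0$ and three phase-preserving copies $C_1,C_2,C_3$, all disjoint from each other and from $R^+$. Moreover, the points $\rho^jx$, for $x\in C_i$ and $0<|j|\le k_1+1$, are defined and avoid all four sets.

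Multiply $\rho$ by the transposition of $Q$ and $C_1$. This is a move (b), with $C=C_2\cup C_3$. Every new run or cycle meeting $Q\cup C_1$ has more than $k_1$ points. Do the same for $\rho'$. Now $\rho=\rho'$ near $R^+$, and all their runs, and all their cycles outside $R^+$, have more than $k_1$ points.

\medskip
\emph{Step 5: matching blocks.} Take a small compact open neighbourhood of $R^+$, and fill in the gaps of at most $k_1$ points between visits to it. This gives a set $Z$, the same for $\rho$ and $\rho'$, and these agree on all arrows into and out of $Z$. Put $U'=U\setminus Z$ and $W=\gen{1_{U'}}$. The restrictions of $\rho$ and $\rho'$ to $U'$ have the same ends, and Lemma \ref{marker}(ii) applies to both with parameter $k_1$.

In each resulting $\rho$-segment, place as many consecutive \emph{blocks} of $b$ points as possible, starting in a fixed phase and leaving at least $p+1$ points free at each extremity. At most $3b$ points of the segment remain. In $K_0(C^*(H|_W))$, ordered by the non-negative functions, let $a$, $c$ and $r$ be the classes of the first points of blocks, of the first points of segments, and of the remaining points. Define $a',c',r'$ from $\rho'$. With $\lambda=\lfloor k_1/2b\rfloor-3$ we have
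\[ba+r=ba'+r',\quad0\le r\le3bc,\quad0\le r'\le3bc',\quad a\ge\lambda c,\quad a'\ge\lambda c'.\]
The class $d=c+c'$ is represented by a function that is full in $W$. Put $a_1=a-4d$. Then
\[b(a'-a_1)\ge bd,\qquad2b(a_1-7bd)\ge(\lambda-11-14b)bd\ge d,\]
since $k_1\gg b^2$. By Lemma \ref{realize}(ii), each of $a-a_1$, $a'-a_1$, $a_1-7bd$ and $a_1$ has a full representative. By Lemma \ref{realize}(i), we can select blocks of $\rho'$ and of $\rho$, with first points of class $a_1$, and a bisection between these sets of first points.

Extend this bisection along the selected blocks to a map $g$ that intertwines $\rho'$ and $\rho$ inside them. Let $g$ be trivial on $Z$ and at the ends in $U'$. In each phase, the points not yet in the source of $g$, and those not yet in its range, form full sets, because they meet every segment. Lemma \ref{realize}(i) matches them with the opposite of the flux already used in that phase. The resulting $g$ is neutral.

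After move (a) we have $g\rho'g^{-1}=\rho w$ with $w$ neutral. It is supported on the set $Q$ of points of $U'\cap U^+$ that are outside the selected blocks or last in one. Hence
\[[Q]\le r+4bd+a_1\le7bd+a_1\le2a_1.\]
In each selected block choose three points of each phase, all more than $m$ steps from each other and from the extremities of the block. In each phase the chosen points have class $3a_1$, which exceeds the class of $Q\cap U_i$ by the class of a full function. So Lemma \ref{realize}(i) embeds $Q$ in the chosen points, preserving phases. One move (b) removes $w$ and completes the proof.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and necessity in the unital case, follow from the functoriality of $\Pi$. For the converses, Proposition \ref{compute} and Lemma \ref{match} reduce us to showing that a matching gives $C^*(G)\cong C^*(H)$.

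Take a tame model of $\Gamma$ in $H$, by Proposition \ref{exist}, and enumerate the compact open sets. Apply Theorem \ref{unique} to pairs of subsequences. For each $j$, any two sufficiently late terms are then conjugate to within $2^{-j}$ on $t_1,\dots,t_j$, by a unitary commuting with the first $j$ sets. After passing to a subsequence, there are thus unitaries $v_n$ such that all the sequences $v_nt_{a,n}v_n^*$ and $v_n1_Vv_n^*$ converge. The limits satisfy \eqref{rel}, so they define $\varphi:C^*(G)\to C^*(H)$ with
\[\varphi(u)=\lim_nv_nu_nv_n^*\]
for every bisection $u$. In the same way, a tame model of $\Lambda$ in $G$ for $\Theta^{-1}$ gives $\psi:C^*(H)\to C^*(G)$.

Substitute the $l(n)$th term of the second model into the $n$th term of the first. If $l(n)$ grows fast enough, Lemma \ref{persist}(i) shows that this is a tame model of $\Gamma$ in $G$ for the identity matching. We can also ensure that suitable unitary conjugates of its terms converge to $\psi\varphi$ on the generators. Comparing it with the constant model by Theorem \ref{unique}, we see that $\psi\varphi$ is approximately unitarily equivalent to the identity. The same holds for $\varphi\psi$. Elliott's intertwining argument \cite[Corollary 2.3.4]{Ror} now gives an isomorphism $C^*(G)\to C^*(H)$ which is approximately unitarily equivalent to $\varphi$.
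\end{proof}

The isomorphism just constructed induces the same maps as $\Theta$ on $K_0$ and $K_1$ of every ideal generated by a projection. Indeed, these groups are generated by the classes of compact open sets $V$ and of elements of $[[V]]$, on which $\varphi$ agrees with $\Theta$.

\section{An Example}

Let $\alpha$ be a homeomorphism of a compact space $Z$, and let $\omega:\Omega\to\Omega$ be the one-sided shift of an irreducible non-permutation matrix $M$ with $\det(1-M)=\pm1$. Fix a homeomorphism $\xi:Z\times\Omega\to\Omega$. Let $L$ be the one-point compactification of $\{1,2,\dots\}\times\Omega$. On $X=(Z\times L)\sqcup\Omega$, define a local homeomorphism by $\sigma|_\Omega=\omega$ and
\[\sigma(z,\infty)=(\alpha z,\infty),\qquad\sigma(z,n+1,y)=(\alpha z,n,y),\qquad\sigma(z,1,y)=\xi(z,y).\]
Its algebra $A$ is the unital C*-algebra of a labelled space, and has $C(Z)\rtimes_\alpha\Z$ as a quotient. If $\alpha$ is a two-sided full shift, then $A$ has infinitely many gauge-invariant ideals and does not have real rank zero.

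The complement $W$ of $Z\times\{\infty\}$ is the least non-empty open invariant set. Its ideal is Morita equivalent to $\mathcal O_M$, so by \eqref{PV} the map $\partial$ is bijective over $W$. Hence morphisms between non-zero objects of $\Pi(\sigma)$ correspond bijectively to morphisms between their restrictions to $Z$. So $\Pi(A)$ is equivalent to $\Pi(\alpha)$ with a new zero object adjoined, and the unit of $A$ corresponds to $1_Z$. By Theorem \ref{main}, the isomorphism class of $A$ depends neither on $M$ nor on $\xi$.

The diagonal does depend on $M$. A diagonal-preserving isomorphism restricts to the least non-zero ideals, and so preserves $\det(1-M)$ by \cite{MM}. This number is $-1$ for the full $2$-shift and $+1$ for its Cuntz splice. Thus the isomorphisms in Theorem \ref{main} cannot in general be chosen to preserve the diagonal C*-subalgebras.

\end{document}
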